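\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Continuity Points of the Lyapunov Exponent in Smooth Quasi-Periodic Cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $SL(2,\RR)$ cocycles over an arbitrary irrational rotation of the circle. For every $1\le r\le\infty$ we prove that the Lyapunov exponent is positive and continuous on an open and dense set of $C^r$ cocycles, which confirms a conjecture of Wang and You. We also extend the Ma\~n\'e--Bochi theorem from $C^0$ to $C^r$, for every $r<2$, in the homotopy class of the identity: every cocycle in this class is either uniformly hyperbolic or a $C^r$ limit of cocycles with zero exponent. The same dichotomy holds within the Schr\"odinger class. For Diophantine frequencies it fails at $r=2$.
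\end{abstract}

\section{Introduction and Results}

Let $\TT=\RR/\ZZ$ and let $\alpha$ be irrational. A continuous map $A:\TT\to SL(2,\RR)$ defines a quasi-periodic cocycle over $x\mapsto x+\alpha$. Its iterates are
$$
A^n(x)=A(x+(n-1)\alpha)\cdots A(x),\qquad A^{-n}(x)=A^n(x-n\alpha)^{-1},
$$
and its Lyapunov exponent is
$$
L(A)=\lim_{n\to\infty}\frac1n\int_\TT\log\|A^n(x)\|\,dx .
$$
The cocycle is \emph{uniformly hyperbolic} if it has continuous invariant line fields $u$ and $s$ along which vectors contract exponentially in the past and in the future, respectively. The \emph{degree} of $A$ is the number of turns made by $x\mapsto A(x)w$ for $w\ne0$. Degree zero means that $A$ is homotopic to the identity. This is the case for the Schr\"odinger cocycles
$$
S_{v,E}(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix}.
$$
We write $L_v(E)=L(S_{v,E})$, and $\Sigma_v$ for the spectrum of the operator $\psi\mapsto\psi_{j+1}+\psi_{j-1}+v(x+j\alpha)\psi_j$. When $r$ is not an integer, $C^r$ means the closure of $C^\infty$ in the H\"older norm.

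The function $L$ is always continuous at uniformly hyperbolic cocycles and at cocycles with zero exponent. In the $C^0$ topology it has no other point of continuity (Furman \cite{Fu}). More strongly, Bochi \cite{Bo}, following ideas of Ma\~n\'e, proved that a cocycle which is not uniformly hyperbolic is a $C^0$ limit of cocycles with zero exponent. In the analytic topology $L$ is continuous everywhere \cite{GS1,BJ,JKS}.

Wang and You \cite{WY} showed that the smooth case differs from the analytic one. For $\alpha$ of bounded type and every $r\le\infty$, they constructed a point of discontinuity in $C^r$. Later constructions make the exponent drop to zero \cite{WY2}, work in Gevrey classes of index greater than $2$ \cite{GWYZ}, allow more general frequencies \cite{LTY}, and give discontinuity in the energy \cite{XZ}. All of them build a special, very degenerate cocycle at large coupling. On the positive side, continuity is known for Diophantine $\alpha$ in Gevrey classes of index less than $2$ \cite{Kl,CGYZ}, and in the energy for large $C^2$ potentials of cosine type \cite{WZ}. It is also known for the monotonic cocycles of Avila and Krikorian \cite{AK}.

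These results do not say how large the set of discontinuity points is. Two questions about this set are raised in \cite[Remark 1.2]{WY}. The first is the conjecture that $L$ is continuous on an open and dense subset of $C^r$ for $r=1,2,\dots,\infty$. The second is whether $L$ can be continuous at a non-uniformly hyperbolic cocycle homotopic to the identity. In this paper we prove the conjecture for all irrational frequencies, and we show that the answer to the second question changes at $r=2$.

\begin{Theorem}\label{T1}
Let $\alpha$ be irrational and $1\le r\le\infty$. There is an open and dense subset of $C^r(\TT,SL(2,\RR))$ on which $L$ is positive and locally H\"older continuous. In the homotopy class of the identity, the uniformly hyperbolic cocycles form such a set.
\end{Theorem}

\begin{Theorem}\label{T2}
{\rm(a)} Let $\alpha$ be irrational and $0\le r<2$. If $A\in C^r(\TT,SL(2,\RR))$ is homotopic to the identity and is not uniformly hyperbolic, then $A$ is a $C^r$ limit of cocycles with zero Lyapunov exponent. Hence, in this homotopy class, $L$ is continuous at $A$ in the $C^r$ topology if and only if $A$ is uniformly hyperbolic or $L(A)=0$.

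{\rm(b)} Let $\alpha$ be Diophantine and $2\le r\le\infty$. There is a cocycle $A\in C^r(\TT,SL(2,\RR))$, homotopic to the identity and not uniformly hyperbolic, such that $L(A)>0$ and $L$ is continuous at $A$ in the $C^r$ topology.
\end{Theorem}

\begin{Remark}
Theorem \ref{T1} is false for $r=0$ in every nonzero degree. No cocycle of nonzero degree is uniformly hyperbolic, and positive exponents are dense \cite{Av1}, so the discontinuity points are dense.
\end{Remark}

\begin{Remark}
Theorem \ref{T2}{\rm(a)} needs no largeness, no degeneracy and no arithmetic condition. It applies, for instance, to the supercritical almost Mathieu cocycle at every energy in its spectrum. The hypothesis on the homotopy class cannot be dropped for $r\ge1$, by Theorem \ref{T1}. Part {\rm(b)} is a short deduction from the theorem of Wang and Zhang \cite{WZ}, included to show that {\rm(a)} is sharp.
\end{Remark}

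\begin{Remark}
We do not describe all the continuity points in nonzero degree, or for $r\ge2$. It is natural to ask whether, for $r=1$, the definite cocycles of Definition \ref{def} are the only continuity points with positive exponent.
\end{Remark}

The perturbations in Theorem \ref{T2} can be taken in the Schr\"odinger class.

\begin{Theorem}\label{T3}
Let $\alpha$ be irrational and $0\le r<2$.

{\rm(a)} For every $v\in C^r(\TT,\RR)$ and every $E\in\Sigma_v$ there are potentials $v_k\to v$ in $C^r$ with $L_{v_k}(E)=0$.

{\rm(b)} For generic $v\in C^r(\TT,\RR)$, the function $L_v$ vanishes on a residual subset of $\Sigma_v$. In particular $L_v$ is discontinuous at every $E\in\Sigma_v$ with $L_v(E)>0$.
\end{Theorem}

\noindent{\it Outline of the proofs of Theorems \ref{T1} and \ref{T2}.}
In Section 2 we introduce a $C^1$ open class of cocycles, called definite, on which $L$ is continuous. Definiteness is an infinitesimal form of the premonotonicity of \cite{AK}, and the continuity argument is the one used there for monotonic cocycles. The main point is that this class is dense.

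In Section 3 we start from an analytic cocycle near which Avila's acceleration \cite{Av2} is constant. We attach to the family $AR_\theta$ two families of invariant measures, $\nu_\theta^+$ and $\nu^-_\theta$. Informally, they are carried by the tangencies between stable and unstable directions that move to one side, and to the other side, as $\theta$ increases. If both families were nonzero they would cross, and we show that a crossing is incompatible with a positive exponent. So one family vanishes, and in Section 4 we deduce that the cocycle is definite. That collisions of oppositely moving eigenvalues open spectral gaps is an idea of Sinai \cite{Si} and of Goldstein and Schlag \cite{GS2}. In degree zero our density statement is a relative of the Cantor spectrum theorems in \cite{GS2,GJY,HSY}. The relation between acceleration and premonotonicity has recently been studied by Xia and Xu \cite{XX}; we do not use their results.

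In Section 5 we perturb a cocycle on the boundary of uniform hyperbolicity. Such a cocycle describes the bottom of the spectrum of a Jacobi operator. The ground state energy of a box is a semiconcave function of the phase, so it can be flattened, on most of an interval, by a perturbation that is bounded in $C^{1,1}$. This produces the cancellation of expansion used in \cite{Bo,WY}, and lowers $L$ by a fixed factor. A Baire argument completes the proof in Section 6.

\medskip
\noindent{\it The proof of Theorem \ref{T3}.}
(a) If $v\equiv E$ then $L_v(E)=0$. Otherwise we use that $S_{v,E}$ is not uniformly hyperbolic \cite{Jo}. Theorem \ref{T2}(a) gives cocycles with zero exponent converging to $S_{v,E}$, and Lemma \ref{proj} replaces them by Schr\"odinger cocycles.

(b) For an open interval $K$ with rational ends and $n\ge1$, put
$$
\mathcal U_K=\{v:\Sigma_v\cap K\neq\emptyset\},\qquad
\mathcal U_{K,n}=\{v: L_v(E)<1/n\text{ for some }E\in\Sigma_v\cap K\}.
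$$
Both sets are open, because $\Sigma_v$ depends continuously on $v$ and $L$ is upper semicontinuous. By (a), $\mathcal U_{K,n}$ is dense in $\mathcal U_K$. (A zero exponent forces $E\in\Sigma_{v_k}$.) If $v$ avoids the nowhere dense sets $\mathcal U_K\setminus\mathcal U_{K,n}$, then each $\{L_v<1/n\}$ is open and dense in $\Sigma_v$. \qed

\medskip
From now on $\alpha$ is a fixed irrational number, and $C,c$ denote positive constants that may change from line to line.

\section{Some properties of the rotated cocycles}

Put
$$
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad R_\theta=e^{\theta J},\qquad A_\theta=AR_\theta\quad(\theta\in\CC).
$$
The traceless matrices are the matrices $JW$ with $W$ symmetric, and $A^{-1}J=JA^T$ whenever $\det A=1$. We use the following standard facts, for real or complex cocycles.

The function $L$ is upper semicontinuous in $C^0$. Moreover, by unique ergodicity \cite{Fu}, for each $A$ and $\epsilon>0$ there is $C_\epsilon$ such that
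\begin{equation}\label{upper}
\|B^n(x)\|\le C_\epsilon e^{(L(A)+\epsilon)n}\qquad(x\in\TT,\ n\ge0)
\end{equation}
for all $B$ in a $C^0$ neighborhood of $A$. Uniform hyperbolicity is $C^0$ open. It follows from the existence of a strictly invariant cone field, and it fails exactly when some nonzero vector has a bounded two-sided orbit.

If $M$ is uniformly hyperbolic, then $u$ and $s$ are as smooth as $M$ and depend holomorphically on holomorphic parameters. The symmetric matrix
$$
P_M=\frac{us^T+su^T}{2\det(s,u)}
$$
satisfies $P_M(x+\alpha)=M(x)P_M(x)M(x)^T$. The function $L$ is pluriharmonic near $M$, and for symmetric $W$
\begin{equation}\label{deriv}
L(Me^{tJW})=L(M)+\re\Big(t\int_\TT\tr(WP_M)\,dx\Big)+O(t^2).
\end{equation}

The Hermitian form $h(w)=\im(\bar w_1w_2)$ on $\CC^2$ is preserved by $SL(2,\RR)$. If $W$ is real symmetric and $w(t)=e^{itJW}w$ with $t$ real, then
\begin{equation}\label{hflow}
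\frac{d}{dt}h(w(t))=w(t)^*Ww(t).
\end{equation}

\begin{Lemma}\label{cone}
Suppose that $\delta>0$ and $h(M(x)w)\ge h(w)+\delta|w|^2$ for all $x$ and $w$. Then $M$ is uniformly hyperbolic, $h(u)>0>h(s)$, and $\|P_M\|\le C/\delta$, where $C$ depends only on $\|M\|_{C^0}$.
\end{Lemma}

\begin{proof}
The disc $\{h\ge0\}\subset\CC\mathrm P^1$ is mapped into its interior. So $M$ is uniformly hyperbolic, with $u$ inside the disc and $s$ outside. The hypothesis then gives $h(u)\ge c\delta$ and $h(s)\le-c\delta$ for unit vectors, whence $|\det(s,u)|\ge c\delta$.
\end{proof}

In particular, for real $A$ the cocycle $A_\theta$ is uniformly hyperbolic whenever $\im\theta\ne0$. For real $\theta$, let $\Theta_n(\theta,x)$ be a continuous determination, on $\RR^2$, of the argument of $A_\theta^n(x)e_1$. The next lemma is the Thouless formula for this family.

\begin{Lemma}\label{thouless}
Let $A$ be a continuous real cocycle. There are a constant $\kappa_A$ and a probability measure $N_A$ on $\RR/\pi\ZZ$ such that
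\begin{equation}\label{TF}
L(A_\theta)=\kappa_A+\int\log|\sin(\theta-t)|\,dN_A(t)\qquad(\theta\in\CC).
\end{equation}
The support of $N_A$ contains no $t$ for which $A_t$ is uniformly hyperbolic. Moreover,
\begin{align}
N_A((t,t'))&\le\limsup_{n\to\infty}\frac1{\pi n}\int_0^1\big(\Theta_n(t',x)-\Theta_n(t,x)\big)\,dx,\label{count}\\
N_A([t-\eta,t+\eta])&\le C/\log(1/\eta)\qquad(0<\eta<1/2),\label{loghol}
\end{align}
where $C$ depends only on $\|A\|_{C^0}$.
\end{Lemma}

\begin{proof}
The function $\theta\mapsto\det(e_1,A_\theta^n(x)e_1)$ is a homogeneous polynomial of degree $n$ in $(\cos\theta,\sin\theta)$. The angle $\Theta_n$ is strictly increasing in $\theta$ and gains $n\pi$ when $\theta$ gains $\pi$. So this polynomial is a multiple of $\prod_{k=1}^n\sin(\theta-t_k)$ with real $t_k=t_k(x)$. Let $N_A$ be a weak limit point of the measures $\frac1n\int\sum_k\delta_{t_k(x)}\,dx$. Then \eqref{count} holds.

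For $\im\theta\ne0$ the real vector $e_1$ is transverse to $u$ and $s$, by Lemma \ref{cone}. The modulus of the polynomial is therefore comparable with $\|A^n_\theta(x)\|$, and \eqref{TF} follows off the real axis. Both sides are subharmonic, so they agree everywhere. The claim on the support holds because $L$ is harmonic at uniformly hyperbolic parameters. Finally, $\theta=i$ gives $\kappa_A\le C$, and then $L(A_t)\ge0$ gives \eqref{loghol}.
\end{proof}

Suppose that $A_\theta$ is uniformly hyperbolic for all $\theta$ in a real interval. We represent its invariant lines by angles $u_\theta(x)<s_\theta(x)<u_\theta(x)+\pi$, continuous in $\theta$ and in $x\in\RR$. We lift the action of $A_\theta(x)$ on lines to a map $F_\theta(x):\RR\to\RR$ that sends $u_\theta(x)$ to $u_\theta(x+\alpha)$. The maps $F_\theta(x)$ increase strictly with $\theta$. For $\theta'$ close to $\theta$, the graph $u_{\theta'}$ is the limit of the forward iterates of $u_\theta$ under $F_{\theta'}$, and $s_{\theta'}$ is the limit of the backward iterates of $s_\theta$. Hence
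\begin{equation}\label{order}
u_\theta<u_{\theta'}<s_{\theta'}<s_\theta<u_\theta+\pi\qquad\text{for }\theta<\theta'.
\end{equation}

\begin{Lemma}\label{return}
Let $B_k\to A$ uniformly, where $A$ is not uniformly hyperbolic. Let $\theta_k$ be a real number of least modulus such that $B_kR_{\theta_k}$ is not uniformly hyperbolic. Then $\theta_k\to0$ and $L(B_kR_{\theta_k})\le L(B_k)+o(1)$.
\end{Lemma}

\begin{proof}
Suppose that $B_kR_\theta$ is uniformly hyperbolic for $|\theta|\le\eta$, and that $B_k^{-1}A$ turns every vector by less than $\eta$. Then $A$ maps the field of intervals $[u_{-\eta},u_\eta]$ into its interior. These intervals are shorter than $\pi$ by \eqref{order}, so $A$ is uniformly hyperbolic, a contradiction. Thus $\theta_k\to0$.

On the support of $N_{B_k}$ we have $|\theta_k|\le\frac\pi2|\sin t|$. By \eqref{TF} and \eqref{loghol},
$$
L(B_kR_{\theta_k})-L(B_k)\le\int\log\Big(1+\frac{|\theta_k|}{|\sin t|}\Big)dN_{B_k}
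\le CN_{B_k}\big(\{|t|\le|\theta_k|^{1/2}\}\big)+C|\theta_k|^{1/2}\to0 .\qedhere
$$
\end{proof}

For a real $C^1$ cocycle $A$, define the symmetric matrix $Y_A(x)$ by $A'=AJY_A$.

\begin{Definition}\label{def}
The cocycle $A$ is \emph{positive} if there is a continuous real symmetric $X(x)$ such that
\begin{equation}\label{posdef}
Y_A(x)+A(x)^TX(x+\alpha)A(x)-X(x)
\end{equation}
is positive definite for all $x$. It is \emph{negative} if \eqref{posdef} can be made negative definite. It is \emph{definite} if it is positive or negative.
\end{Definition}

The $C^1$ monotonic cocycles of \cite{AK} correspond to $X=0$.

\begin{Lemma}\label{holder}
The definite cocycles form a $C^1$ open set. Each of them has a $C^1$ neighborhood on which $|L(A)-L(B)|\le C\|A-B\|_{C^0}^{1/2}$.
\end{Lemma}

\begin{proof}
Consider a positive cocycle of degree $d$. With the same $X$, the matrix \eqref{posdef} is at least $2c\,\Id$ for all $A$ in a $C^1$ neighborhood. This proves openness. For such $A$ put
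$$
A^{(t)}(x)=e^{tJX(x+\alpha)}A(x+t)e^{-tJX(x)} .
$$
The derivative of $A^{-1}A^{(t)}$ at $t=0$ is $J$ times \eqref{posdef}. Hence, for small $t>0$, the lifted action of $A^{(t)}(x)$ on angles is at least that of $A(x)R_{ct}$. When we iterate, the conjugating factors cancel except at the two ends, and we get
$$
\Theta_n(ct,x)\le\Theta_n(0,x+t)+2\pi .
$$
Since $\Theta_n(0,x+1)=\Theta_n(0,x)+2\pi nd$, the integral of $\Theta_n(0,x+t)-\Theta_n(0,x)$ over $[0,1]$ equals $2\pi ndt$. So $N_A((0,ct))\le2dt$ by \eqref{count}.

The same applies to $A_\theta$ for small real $\theta$, and $N_A$ has no atoms. Therefore, on a smaller neighborhood, $N_A$ has density at most $2d/c$ on a fixed interval around $0$. Negative cocycles are treated in the same way, with $t<0$.

Now \eqref{TF} gives, for $0<\delta\le1$,
$$
0\le L(A_{i\delta})-L(A)=\frac12\int\log\Big(1+\frac{\sinh^2\delta}{\sin^2t}\Big)dN_A(t)\le C\delta .
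$$
By Lemma \ref{cone} and \eqref{deriv}, applied along a short path of real cocycles from $A$ to $B$, we have $|L(A_{i\delta})-L(B_{i\delta})|\le C\|A-B\|_{C^0}/\delta$. Take $\delta=\|A-B\|_{C^0}^{1/2}$.
\end{proof}

\section{The construction of the measures $\nu_\theta^\pm$}

For $\varrho>0$, let $\mathcal A_\varrho$ be the space of real cocycles with a bounded holomorphic extension to the strip $|\im z|<\varrho$, with the supremum distance. The goal of this section and the next is the following.

\begin{Proposition}\label{dense}
Every nonempty open set $\mathcal U\subset\mathcal A_\varrho$ contains a definite cocycle $A$ with $L(A)>0$. If the cocycles in $\mathcal U$ have degree zero, then $A$ is uniformly hyperbolic.
\end{Proposition}

For an analytic $SL(2,\CC)$ cocycle $M$ put $f_M(y)=L(M(\cdot+iy))$. We use three published results.

\begin{itemize}
\item[(I)] (Avila \cite{Av1}.) Cocycles with positive exponent are dense in $\mathcal A_\varrho$.
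\item[(II)] (Avila \cite[Theorems 5 and 6]{Av2}.) The function $f_M$ is convex and piecewise affine, with slopes in $2\pi\ZZ$. If $f_M(y)>0$, then $M(\cdot+iy)$ is uniformly hyperbolic if and only if $f_M$ is affine near $y$.
\item[(III)] (The edge-of-the-wedge theorem, in its reflection form \cite{Ru}.) Let $p\in\RR^2$ and let $B\subset\CC^2$ be a ball centered at $p$. Let $F$ be holomorphic on $B\cap\{\im\theta>0,\ \im t>0\}$, and suppose that $\im F$ tends to $0$ at the real points of $B$. Then $F$ extends holomorphically to a neighborhood of $p$, and is real at real points.
\end{itemize}

For real $M$ the function $f_M$ is even, and its right slope at $0$ is $2\pi$ times a nonnegative integer, the acceleration. By (I) we can choose $A\in\mathcal U$ whose acceleration $\omega$ is minimal among the cocycles in $\mathcal U$ with positive exponent. Fix $y_0>0$, with $2y_0<\varrho$, such that $f_A$ is affine on $[0,2y_0]$.

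By (II), the cocycles $A(\cdot\pm iy_0)$ are uniformly hyperbolic. The slope is continuous on uniformly hyperbolic cocycles, hence locally constant. So $A$ has a neighborhood $\mathcal V$ among the complex cocycles on the strip, with its real elements in $\mathcal U$, such that for $M\in\mathcal V$
$$
M(\cdot\pm iy_0)\text{ is uniformly hyperbolic},\qquad f_M'(\pm y_0)=\pm2\pi\omega,\qquad f_M(\pm y_0)>2\pi\omega y_0 .
$$
By convexity $f_M>0$ on $[-y_0,y_0]$. Define on $\mathcal V$
$$
D^\pm(M)=f_M(0)-f_M(\pm y_0)+2\pi\omega y_0 .
$$
These functions have the following properties.

\begin{itemize}
\item[(D1)] $D^\pm\ge0$, by convexity. If $M$ is real, its acceleration is at least $\omega$ by minimality, so $f_M$ is affine on $[0,y_0]$ and $D^\pm(M)=0$. Being upper semicontinuous, $D^\pm$ is continuous at real cocycles.
\item[(D2)] $D^\pm$ is pluriharmonic near every uniformly hyperbolic $M\in\mathcal V$.
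\item[(D3)] If $0<y\le y_0$ and $D^+(M)<2\pi y$, then $M(\cdot+iy)$ is uniformly hyperbolic. Indeed, otherwise $f_M$ has a corner at $y$. Its slope on $(0,y)$ is then at most $2\pi(\omega-1)$, which gives $D^+(M)\ge2\pi y$.
\end{itemize}

Fix a small $\theta_0>0$ such that $A_\theta\in\mathcal V$ for $|\theta|\le2\theta_0$, and put
$$
I=[-\theta_0,\theta_0],\qquad\Delta=\{|\theta|<2\theta_0,\ \im\theta>0\}.
$$
Write $P_\theta(x+iy)$ for the matrix $P$ of the cocycle $A_\theta(\cdot+iy)$ at the point $x$. It is holomorphic in $(\theta,x+iy)$ wherever this cocycle is uniformly hyperbolic. It is bounded on the lines $y=\pm y_0$. For $\theta\in\Delta$, \eqref{hflow} and Lemma \ref{cone} give
\begin{equation}\label{Pbound}
\|P_\theta(x+iy)\|\le C/\im\theta\qquad\text{for }|y|\le c\im\theta .
\end{equation}

Let $\mathcal W$ be the space of bounded, $1$-periodic, holomorphic functions on the strip with values in the complex symmetric matrices. For $\theta\in\Delta$ and $W\in\mathcal W$ define
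\begin{equation}\label{nu}
\nu^\pm_\theta(W)=i\int_\TT\tr(WP_\theta)(x)\,dx-i\int_\TT\tr(WP_\theta)(x\pm iy_0)\,dx .
\end{equation}
This is holomorphic in $\theta$, and by \eqref{deriv}
\begin{equation}\label{Dexp}
D^\pm(A_\theta e^{tJW})=D^\pm(A_\theta)+\im\big(t\,\nu_\theta^\pm(W)\big)+O(t^2).
\end{equation}

Let $\mu$ be a finite measure on $\TT$ with values in the real positive semidefinite matrices, and write $\mu(W)=\int\tr(W\,d\mu)$. We call $\mu$ \emph{invariant} for a real cocycle $B$ if
$$
\mu\big(B^TW(\cdot+\alpha)B\big)=\mu(W)\qquad\text{for all continuous }W .
$$

\begin{Lemma}\label{measures}
For each $W\in\mathcal W$, the function $\theta\mapsto\nu^\pm_\theta(W)$ extends holomorphically across $I$. For $\theta\in I$, the functional $\nu_\theta^\pm$ is a positive semidefinite measure, invariant for $A_\theta$.
\end{Lemma}

\begin{proof}
By linearity we may assume that $W$ is real and positive definite on $\TT$. Fix $\theta_1\in I$ and consider $D^\pm(A_\theta e^{tJW})$ for $(\theta,t)$ near $(\theta_1,0)$. When $\im\theta>0$ and $\im t>0$, the cocycle is uniformly hyperbolic, by \eqref{hflow} and Lemma \ref{cone}. On this wedge $D^\pm=\im F$ with $F$ holomorphic, by (D2). By (D1) and (III), $F$ extends to a neighborhood of $(\theta_1,0)$ and is real at real points.

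Comparing with \eqref{Dexp}, we find $\nu_\theta^\pm(W)=\partial_tF(\theta,0)$ for $\im\theta>0$. This gives the extension. Since $\im F\ge0$ on the closed wedge, $\nu^\pm_{\theta_1}(W)\ge0$. Thus $\nu_{\theta_1}^\pm$ is a positive functional on a dense space containing $\Id$, and so it is a positive semidefinite measure.

For $\theta\in\Delta$, the invariance of $P_\theta$ gives $\nu_\theta^\pm(A_\theta^TW(\cdot+\alpha)A_\theta)=\nu_\theta^\pm(W)$. The test function on the left is a finite combination of fixed elements of $\mathcal W$, with coefficients entire in $\theta$. So the identity extends to $I$.
\end{proof}

Let $m^\pm_\theta=\tr\nu_\theta^\pm$. These positive measures have bounded mass and depend weakly continuously on $\theta\in I$. On $I\times\TT\times\TT$ consider the finite positive measure
$$
\Gamma=(\theta_0^2-\theta^2)^4\,d\theta\;m^+_\theta(dx)\;m^-_\theta(dx').
$$
The next lemma expresses that the two families move in opposite directions.

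\begin{Lemma}\label{transversal}
The image of $\Gamma$ under $(\theta,x,x')\mapsto x'-x$ has a continuous density $g$ on $\TT$.
\end{Lemma}

\begin{proof}
Put $W_n(z)=e^{2\pi inz}\Id$. The Fourier coefficients of the image measure are
$$
\hat g(n)=\int_I(\theta_0^2-\theta^2)^4\,\nu_\theta^+(W_n)\,\nu^-_\theta(W_{-n})\,d\theta .
$$
Let $n>0$ and $\theta\in\Delta$, and write $\delta=\im\theta$. In the first integral of \eqref{nu}, move the contour to $y=c\delta$ for $\nu^+_\theta(W_n)$, and to $y=-c\delta$ for $\nu_\theta^-(W_{-n})$. By \eqref{Pbound},
$$
|\nu^+_\theta(W_n)|+|\nu_\theta^-(W_{-n})|\le C\delta^{-1}e^{-cn\delta}.
$$
Now use Cauchy's theorem to replace $I$ by the upper half of the circle $|\theta|=\theta_0$. There $|\theta_0^2-\theta^2|=2\theta_0\delta$, so
$$
|\hat g(n)|\le C\int\delta^2e^{-cn\delta}\,|d\theta|\le Cn^{-3}.
$$
As $\hat g(-n)=\overline{\hat g(n)}$, the Fourier series converges absolutely.
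\end{proof}

\begin{Lemma}\label{crossing}
$\Gamma=0$.
\end{Lemma}

\begin{proof}
Let $\mathcal Q$ be the compact set of real positive semidefinite matrices of trace one. For almost every $\theta$ we can write $\nu_\theta^\pm=Q^\pm(\theta,x)\,m^\pm_\theta$ with Borel maps $Q^\pm:I\times\TT\to\mathcal Q$. For $n\in\ZZ$ put
$$
\tau_n(\theta,x,Q)=\tr\big(A_\theta^n(x)\,Q\,A_\theta^n(x)^T\big),\qquad
\Phi(\theta,x,Q)=\Big(\theta,\ x+\alpha,\ \frac{A_\theta(x)QA_\theta(x)^T}{\tau_1(\theta,x,Q)}\Big).
$$
Lift $m_\theta^\pm$ to the graph of $Q^\pm$. The invariance of $\nu_\theta^\pm$ then reads
\begin{equation}\label{quasi}
\int(\varphi\circ\Phi^n)\,\tau_n\,dm_\theta^\pm=\int\varphi\,dm^\pm_\theta .
\end{equation}

Lift $\Gamma$ in the same way and multiply it by $k_\eta(x'-x)$, where $k_\eta\ge0$ is a continuous approximate identity. The resulting masses tend to $g(0)$ as $\eta\to0$. Let $\gamma$ be a weak limit point. It is carried by $\{x'=x\}$, so it is a finite measure in the variables $(\theta,x,Q^+,Q^-)$. Write $\tau_n^\pm=\tau_n(\theta,x,Q^\pm)$, and let $\Phi$ act on both $Q^+$ and $Q^-$. Apply \eqref{quasi} first to both factors, and then to the second factor only. Using the continuity of $g$, we obtain
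\begin{equation}\label{two}
\int(\varphi\circ\Phi)\,\tau_1^+\tau_1^-\,d\gamma=\int\varphi\,d\gamma,
\qquad\quad
\int\tau_n^-\,d\gamma=\lim_{\eta\to0}\int k_\eta(t-n\alpha)g(t)\,dt=g(n\alpha).
\end{equation}

\emph{Step 1: the only finite $\Phi$-invariant measure absolutely continuous with respect to $\gamma$ is zero.}
Since $g$ is bounded, $\sum_{n\in\ZZ}\tau_n^-/(1+n^2)$ is finite $\gamma$-almost everywhere. So the projection of $\gamma$ to $I\times\TT$ is carried by the set $Z$ of pairs $(\theta,x)$ for which some $w\ne0$ satisfies $|A^n_\theta(x)w|=O(|n|)$ as $n\to\pm\infty$. We have $L(A_\theta)>0$ for every $\theta\in I$. By the Oseledets theorem, each section of $Z$ with $\theta$ fixed has Lebesgue measure zero. On the other hand, a finite $\Phi$-invariant measure projects to the product of a measure on $I$ with Lebesgue measure, by unique ergodicity. It therefore gives no mass to $Z$.

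\emph{Step 2: $Q^+=Q^-$ almost everywhere.}
The function $\beta=\tr(Q^+JQ^-J^T)$ is nonnegative. Since $A_\theta^TJA_\theta=J$, it satisfies $\beta\circ\Phi=\beta/(\tau_1^+\tau_1^-)$. By \eqref{two} the measure $\beta\gamma$ is invariant, so $\beta=0$ almost everywhere. But $\beta=0$ means that the range of $Q^+$ is orthogonal to $J$ times the range of $Q^-$. Then both matrices have rank one and the same range, so they are equal.

\emph{Step 3.}
By Step 2 and \eqref{two}, the operator $V\varphi=\tau_1^-\cdot(\varphi\circ\Phi)$ is an isometry of $L^2(\gamma)$, and $\langle V^n1,1\rangle=g(n\alpha)$. By the mean ergodic theorem, $\frac1N\sum_{n<N}V^n1$ converges to a function $\varphi$ with $V\varphi=\varphi$. It satisfies
$$
\langle\varphi,1\rangle=\lim_{N\to\infty}\frac1N\sum_{n<N}g(n\alpha)=\int_\TT g\,dt=\Gamma(I\times\TT\times\TT).
$$
The equation $V\varphi=\varphi$ and \eqref{two} show that $\varphi^2\gamma$ is invariant. By Step 1, $\varphi=0$.
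\end{proof}

\section{The proof of Theorem \ref{T1}}

We first finish the proof of Proposition \ref{dense}. By Lemma \ref{crossing}, the product $\nu^+_\theta(\Id)\,\nu_\theta^-(\Id)$ vanishes on $I$. Both factors are analytic, so one of them vanishes identically. The substitution $(x,\alpha)\mapsto(-x,-\alpha)$ exchanges the two signs, and exchanges positive and negative cocycles. So we may assume that $\nu^+_\theta(\Id)\equiv0$.

By \eqref{Dexp} with $W=\Id$, the function $\nu_\theta^\pm(\Id)$ gives the gradient of $\theta\mapsto D^\pm(A_\theta)$ in $\Delta$. Together with (D1) this yields
\begin{equation}\label{Dzero}
D^+(A_\theta)=0,\qquad D^-(A_\theta)\le C\im\theta\qquad(|\theta|\le\theta_0,\ \im\theta\ge0).
\end{equation}

\begin{Lemma}\label{degzero}
If $A$ has degree zero, then $A$ is uniformly hyperbolic.
\end{Lemma}

\begin{proof}
Take $\theta=i\theta_0$. By \eqref{Dzero}, $f_{A_\theta}$ has slope $2\pi\omega$ on $[0,y_0]$. Using the polar decomposition, join $A$ to $\Id$ by a path of real cocycles $B$ holomorphic in a common strip. All the cocycles $BR_\theta$ are uniformly hyperbolic, so the slope of $f_{BR_\theta}$ at $0$ is constant along the path. It vanishes for $B=\Id$. Hence $\omega=0$, the function $f_A$ is constant near $0$, and (II) applies.
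\end{proof}

\begin{Lemma}\label{slope}
Every nonzero invariant measure $\mu$ for $A$ satisfies $\mu(Y_A)>0$.
\end{Lemma}

\begin{proof}
Let $\mathcal K$ be the Hilbert space obtained from the continuous functions $\xi:\TT\to M_2(\CC)$ with the seminorm $\|\xi\|^2=\mu(\xi^*\xi)$. Continuous matrix functions $M$ act on $\mathcal K$ by left multiplication. The operator
$$
(U\xi)(x)=\xi(x+\alpha)A(x)
$$
is unitary, because $\mu$ is invariant, and $UM=M(\cdot+\alpha)U$. We use two facts about the operator $U-M$.

First, $U-M$ is invertible if the cocycle $M$ is uniformly hyperbolic. Indeed $(U^{-1}M)^n=U^{-n}M^n$, where $M^n$ is the cocycle iterate, and the projections onto $u$ and $s$ commute with $U^{-1}M$. So $U^{-1}M$ has no spectrum on the unit circle.

Second, under the hypothesis of Lemma \ref{cone} we have $\|(U-M)^{-1}\|\le C/\delta$. To see this, write $h(w)=w^*\mathsf hw$. The constant matrix $\mathsf h$ commutes with $U$, so
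$$
\delta\|\xi\|^2\le\langle\mathsf hM\xi,M\xi\rangle-\langle\mathsf hU\xi,U\xi\rangle\le C\|\xi\|\,\|(U-M)\xi\| .
$$

\emph{Step 1: a resolvent bound.}
Put $G(\theta,z)=(U-A_\theta(\cdot+z))^{-1}$. Complex conjugation gives $D^+(A_\theta)=D^-(A_{\bar\theta})$. By \eqref{Dzero}, (D3) and Lemma \ref{cone}, there is $c_1>0$ such that $A_\theta(\cdot+z)$ is uniformly hyperbolic whenever
$$
|\theta|\le\theta_0,\qquad0\le\im z\le y_0,\qquad\im\theta>-c_1\im z .
$$
Fix a small $c_2>0$. For all small $\delta>0$ the curve $\theta(z)=i\delta-c_2\sin2\pi z$, $0\le\im z\le y_0$, stays in this region. Thus $G(\theta(z),z)$ is holomorphic and $1$-periodic. Its norm is at most $C/\delta$ on $\im z=0$, by the second fact. It is at most $C$ on $\im z=y_0$, by compactness. By the maximum principle it is at most $C/\delta$ on the whole strip. Given $\sigma\ge0$, take $z=iy$ and $\delta=\sigma y+c_2\sinh2\pi y$. We get
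\begin{equation}\label{resolvent}
\|G(i\sigma y,iy)\|\le C/y\qquad\text{for all small }y>0 .
\end{equation}

\emph{Step 2: first order perturbation.}
Let $T=J^{-1}A^{-1}(U-A)$, let $\mathcal K_0=\ker T$, and let $\Pi$ be the orthogonal projection onto $\mathcal K_0$. From $A^{-1}J=JA^T$ one finds $T^*=JU^{-1}(A-U)$. So $\ker T^*=\mathcal K_0$, and the range of $T$ is dense in $\mathcal K_0^\perp$. Also
$$
J^{-1}A^{-1}\big(U-A_{i\sigma y}(\cdot+iy)\big)=T-iy(Y_A+\sigma)+O(y^2).
$$
Apply this operator to $\xi+iy\zeta$, where $\xi\in\mathcal K_0$ and $\zeta\in\mathcal K$. Using \eqref{resolvent} and letting $y\to0$, we obtain
$$
\|\xi\|\le C\|T\zeta-(Y_A+\sigma)\xi\| .
$$
The infimum over $\zeta$ gives $\|\xi\|\le C\|\Pi(Y_A+\sigma)\xi\|$. This holds for every $\sigma\ge0$. Hence the self-adjoint operator $\Pi Y_A\Pi$ on $\mathcal K_0$ has no spectrum in $(-\infty,0]$. The constant function $\Id$ is a nonzero element of $\mathcal K_0$, so $\mu(Y_A)=\langle Y_A\Id,\Id\rangle>0$.
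\end{proof}

\noindent{\it Proof of Proposition \ref{dense}.}
Suppose that $A$ is not positive. Then the affine space of functions \eqref{posdef} does not meet the open cone of positive definite functions. The Hahn--Banach theorem gives a nonzero positive semidefinite measure $\mu$ which vanishes on all the functions $A^TX(\cdot+\alpha)A-X$ and satisfies $\mu(Y_A)\le0$. This contradicts Lemma \ref{slope}. The statement in degree zero is Lemma \ref{degzero}. \qed

\medskip
\noindent{\it Proof of Theorem \ref{T1}.}
Each $\mathcal A_\varrho$ embeds continuously in $C^r$, and the union of these spaces is dense. By Proposition \ref{dense}, the definite cocycles with positive exponent are dense in $C^r$. By Lemma \ref{holder} they form an open set, on which $L$ is locally H\"older continuous. In degree zero the uniformly hyperbolic cocycles are open, and they are dense by Proposition \ref{dense}. On them $L$ is positive, and locally Lipschitz by \eqref{deriv}. \qed

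\section{The construction of the perturbations $\tilde A_k$}

\begin{Proposition}\label{drop}
Let $A$ be a smooth real cocycle which is not uniformly hyperbolic, with $L(A)>0$. Suppose that $A_\theta$ is uniformly hyperbolic for all small $\theta<0$, or for all small $\theta>0$. Then there are $C^{1,1}$ cocycles $\tilde A_k$, converging to $A$ in $C^r$ for every $r<2$, such that $L(\tilde A_k)\le\frac9{10}L(A)$.
\end{Proposition}

After conjugating by $\operatorname{diag}(1,-1)$ if necessary, we may assume that $A_\theta$ is uniformly hyperbolic for $-\eta\le\theta<0$. For real functions $a>0$ and $v$ on $\TT$, write $a_j=a(x+j\alpha)$ and $v_j=v(x+j\alpha)$, and put
$$
(H(x)\psi)_j=-a_j\psi_{j+1}-a_{j-1}\psi_{j-1}+v_j\psi_j,\qquad
T_v=\begin{pmatrix}v/a&-1/a\\a&0\end{pmatrix}.
$$
The equation $H(x)\psi=0$ says that $w_j=(\psi_j,a_{j-1}\psi_{j-1})$ satisfies $w_{j+1}=T_v(x+j\alpha)w_j$. We write $H_\Lambda(x)$ for the restriction of $H(x)$ to an interval $\Lambda\subset\ZZ$.

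\begin{Lemma}\label{jacobi}
There are smooth functions $a>0$ and $v$ on $\TT$, and a smooth map $Z:\RR\to SL(2,\RR)$ with $Z(x+1)=\pm Z(x)$, such that
$$
A(x)=\pm Z(x+\alpha)^{-1}T_v(x)Z(x).
$$
Moreover $H(x)\ge0$ for all $x$, and $0$ belongs to the spectrum of $H(x)$ for some $x$.
\end{Lemma}

\begin{proof}
We use the notation of \eqref{order}. Replacing $A$ by $-A$ if necessary, we may assume that $F_\theta$ lifts the action of $A_\theta$ on vectors. For $-\eta<\theta<0$, the forward iterates of the graph $u_{-\eta}$ under $F_\theta$ lie below $u_\theta$, hence below $s_{-\eta}$. Letting $\theta\to0$, we see that its iterates under $F_0$ are at most $s_{-\eta}<u_{-\eta}+\pi$. They lie strictly above $u_{-\eta}$, because $F_0>F_{-\eta}$. So the unit vector $\xi(x)$ with argument $u_{-\eta}(x)$ satisfies
\begin{equation}\label{discon}
\det\big(\xi(x+n\alpha),A^n(x)\xi(x)\big)>0\qquad(n\ge1).
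\end{equation}
The field $\xi$ is smooth, and $\xi(x+1)=\pm\xi(x)$. Define
$$
a(x)=\frac1{\det(\xi(x+\alpha),A(x)\xi(x))},\qquad
Z(x)w=\begin{pmatrix}\det(\xi(x),w)\\ a(x-\alpha)\det\big(A(x-\alpha)\xi(x-\alpha),w\big)\end{pmatrix}.
$$
Then $\det Z=1$. The matrix $Z(x+\alpha)A(x)Z(x)^{-1}$ is $1$-periodic and has second row $(a(x),0)$, so it equals $T_v(x)$ for some smooth $v$.

The numbers in \eqref{discon} form a solution $\psi_n$ of the equation $H(x)\psi=0$ with $\psi_0=0$. Hence $\det H_{[1,n]}(x)=a_1\cdots a_n\psi_{n+1}/\psi_1>0$ for all $n$ and $x$. By Sylvester's criterion, $H(x)\ge0$. Since $A$ is not uniformly hyperbolic, some $H(x)$ has a nonzero bounded solution, and then $0$ is in its spectrum.
\end{proof}

It is now enough to find real functions $W_k$, bounded in $C^{1,1}$ and tending to $0$ uniformly, with $L(T_{v+W_k})\le\frac9{10}L(T_v)$. Indeed, such functions tend to $0$ in $C^r$ for every $r<2$, and we can take $\tilde A_k=\pm Z(\cdot+\alpha)^{-1}T_{v+W_k}Z$.

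Let $q=q_k$ be a large denominator of the continued fraction of $\alpha$, and let $\ell$ be the distance from $q_{k-1}\alpha$ to $\ZZ$. Then $1/(2q)<\ell\le1/q$. The first $q$ translates, under the rotation, of an interval of length $\ell$ have disjoint interiors. Put
$$
\Lambda=[0,q-1]\cap\ZZ,\qquad\Lambda_0=[q/3,2q/3]\cap\ZZ .
$$
The constants below depend only on $a$ and $v$.

\begin{Lemma}\label{ground}
There are a number $0<\kappa\le C\ell^2$ and a closed interval $K$ of length $\ell$ with the following properties. The lowest eigenvalue $E(x)$ of $H_\Lambda(x)-\kappa1_{\Lambda_0}$ satisfies
$$
|E|\le C\ell^2,\qquad|E'|\le C\ell,\qquad E''\le C\qquad\text{on }K .
$$
For $x\in K$, its normalized eigenvector $\psi$ satisfies $\sum_{j\in\Lambda_0}\psi_j^2\ge1/2$.
\end{Lemma}

\begin{proof}
Let $E_0(x)\ge0$ be the lowest eigenvalue of $H_{\Lambda_0}(x)$. Both $E$ and $E_0$ are simple eigenvalues, hence smooth. Both are minima of the functions $\langle H(x)\phi,\phi\rangle$, up to constants, over unit vectors $\phi$. So $E''\le C$ and $E_0''\le C$.

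Choose $\chi$ supported in $\Lambda_0$ with $\sum_j\chi_j^2=1$ and $b:=\sum_j(\chi_{j+1}-\chi_j)^2\le Cq^{-2}$. Let $\chi^{(m)}$, $m\in\ZZ$, be its translates. For finitely supported real $\phi$, the IMS localization formula gives
$$
(\min E_0)\|\phi\|^2\le\sum_m\big\langle H(x)\chi^{(m)}\phi,\chi^{(m)}\phi\big\rangle
=\langle H(x)\phi,\phi\rangle+b\sum_ja_j\phi_j\phi_{j+1}.
$$
As $0$ is in the spectrum of some $H(x)$, there is $x_0$ with $E_0(x_0)\le C\ell^2$. Next, $E_0\ge0$ and
$$
E_0(x_0+t)+E_0(x_0-t)\le2E_0(x_0)+Ct^2 .
$$
So we can choose $\kappa=C\ell^2$ such that $E_0\le\kappa/2$ on $[x_0-2\ell,x_0+2\ell]$. On this interval $-\kappa\le E\le E_0-\kappa\le-\kappa/2$. Since $H_\Lambda\ge0$, we also have $E\ge-\kappa\sum_{j\in\Lambda_0}\psi_j^2$, which proves the last claim.

Let $K=[x_0-\ell/2,x_0+\ell/2]$. For $x\in K$, the inequalities $E(x\pm\ell)\le E(x)\pm\ell E'(x)+C\ell^2$ give $|E'(x)|\le C\ell$.
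\end{proof}

There is no useful lower bound on $E''$, so we do not use $E$ itself as a perturbation. Lemma \ref{envelope} provides a function $\tilde E$ on $K$ with
$$
|\tilde E|\le C\ell^2,\qquad|\tilde E'|\le C\ell,\qquad|\tilde E''|\le C,
$$
which equals $E$ on a subset of measure at least $\frac78\ell$. Let $\rho$ be a smooth cutoff, supported in the interior of $K$ and equal to $1$ on an interval of length $\frac78\ell$, with $|\rho^{(j)}|\le C\ell^{-j}$ for $j\le2$. Define
$$
W_k(x+j\alpha)=-\rho(x)\big(\tilde E(x)+\kappa1_{\Lambda_0}(j)\big)\qquad(x\in K,\ j\in\Lambda),
$$
and $W_k=0$ elsewhere. Then $\|W_k\|_{C^0}\le C\ell^2$ and $\|W_k\|_{C^{1,1}}\le C$. The set
$$
K_0=\{x\in K:\rho(x)=1,\ \tilde E(x)=E(x)\}
$$
has measure $|K_0|\ge\frac34\ell$, so $q|K_0|\ge\frac38$.

Write $\tilde T=T_{v+W_k}$ and $\lambda=L(T_v)+\epsilon$, with $\epsilon>0$ small. For large $k$, \eqref{upper} gives $\|\tilde T^n\|\le C_\epsilon e^{\lambda n}$ for all $n\ge0$.

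\begin{Lemma}\label{cancel}
For $x\in K_0$ we have $\|\tilde T^q(x)\|\le C\,C_\epsilon\sqrt q\,e^{2\lambda q/3}$.
\end{Lemma}

\begin{proof}
For $x\in K_0$, the eigenvector $\psi$ of Lemma \ref{ground} solves the equation on $\Lambda$ with potential $v+W_k$, energy $0$, and $\psi_{-1}=\psi_q=0$. The corresponding orbit $w_j$ of $\tilde T$ satisfies $|w_0|,|w_q|\le C$, and $|w_m|\ge(2q)^{-1/2}$ for some $m\in\Lambda_0$. Put
$$
e=w_m/|w_m|,\qquad M_1=\tilde T^m(x)^{-1},\qquad M_2=\tilde T^{q-m}(x+m\alpha).
$$
Then $|M_ie|\le C\sqrt q$ and $\|M_i\|\le C_\epsilon e^{2\lambda q/3}$. For every vector $w$,
$$
M_1^{-1}w=\det(w,M_1Je)\,e+\det(M_1e,w)\,Je .
$$
Therefore $\|\tilde T^q(x)\|=\|M_2M_1^{-1}\|\le\|M_1\|\,|M_2e|+|M_1e|\,\|M_2\|$.
\end{proof}

\noindent{\it Proof of Proposition \ref{drop}.}
A typical orbit visits $K_0$ with frequency $|K_0|\le1/q$. The blocks of length $q$ that start at these visits are disjoint, and they fill a proportion $q|K_0|\ge\frac38$ of the orbit. Apply Lemma \ref{cancel} on these blocks and \eqref{upper} on the stretches between them. This gives
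$$
L(\tilde T)\le\Big(1-\frac{q|K_0|}3\Big)\lambda+\frac{\log(C\,C_\epsilon^2\sqrt q)}q\le\frac78\big(L(T_v)+\epsilon\big)+o(1).
$$
For small $\epsilon$ and large $k$ this is at most $\frac9{10}L(T_v)$. \qed

\section{The proof of Theorem \ref{T2}}

Let $\mathcal N\subset C^r(\TT,SL(2,\RR))$ be the set of cocycles of degree zero that are not uniformly hyperbolic. It is closed, so it is a Baire space. The restriction $L|_{\mathcal N}$ is upper semicontinuous, so its continuity points are dense in $\mathcal N$.

\medskip
\noindent{\it Proof of} (a). It suffices to show that $L$ vanishes at every continuity point $A$ of $L|_{\mathcal N}$. Suppose that $L(A)>0$.

By Proposition \ref{dense} there are analytic uniformly hyperbolic cocycles $B_k\to A$ in $C^r$. Let $\theta_k$ be given by Lemma \ref{return}. The cocycles $B_kR_{\theta_k}$ belong to $\mathcal N$ and converge to $A$, so their exponents converge to $L(A)$. By the choice of $\theta_k$, they satisfy the hypotheses of Proposition \ref{drop} for large $k$. A diagonal choice gives cocycles $\tilde B_k\to A$ in $C^r$ with
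$$
\limsup_kL(\tilde B_k)\le\tfrac9{10}L(A).
$$
A second use of Lemma \ref{return} gives $\tilde\theta_k\to0$ such that $\tilde B_kR_{\tilde\theta_k}\in\mathcal N$ and $\limsup_kL(\tilde B_kR_{\tilde\theta_k})\le\frac9{10}L(A)$. This contradicts the continuity of $L|_{\mathcal N}$ at $A$. \qed

\medskip
\noindent{\it Proof of} (b). Let $\mathcal C\subset C^2(\TT,\RR)$ be the open set of functions with exactly two critical points, both nondegenerate. Wang and Zhang \cite{WZ} proved that, for Diophantine $\alpha$ and each $v\in\mathcal C$, one has $L_{\lambda v}(E)\ge\frac12\log\lambda$ for all $E\in\RR$ once $\lambda$ is large enough. Thus $\mathcal C$ is the union, over the integers $m\ge2$, of the sets
$$
\mathcal C_m=\{v\in\mathcal C:\ L_{mv}(E)\ge\tfrac12\log m\ \text{ for all }E\}.
$$
These sets are closed in $\mathcal C$, by upper semicontinuity. So some $\mathcal C_m$ has an interior point $v$, which we may take to be smooth. Fix $E\in\Sigma_{mv}$. By Lemma \ref{proj}, $L\ge\frac12\log m$ on a $C^2$ neighborhood of the cocycle $S_{mv,E}\in\mathcal N$.

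Choose a continuity point $A$ of $L|_{\mathcal N}$ in this neighborhood. If $B_k\to A$ in $C^r$, Lemma \ref{return} gives
$$
\liminf_kL(B_k)\ge\lim_kL(B_kR_{\theta_k})=L(A).
$$
Together with upper semicontinuity, this shows that $L$ is continuous at $A$. \qed

\appendix
\section{Appendix}

\subsection{Approximation of semiconcave functions}

The following lemma is a standard use of the convex envelope.

\begin{Lemma}\label{envelope}
Let $K$ be a closed interval of length $\ell$. Let $E\in C^2(K)$ satisfy $|E|\le C_0\ell^2$, $|E'|\le C_0\ell$ and $E''\le C_0$. Then there is $\tilde E\in C^{1,1}(K)$ which equals $E$ on a set of measure at least $\frac78\ell$ and satisfies $|\tilde E|\le C\ell^2$, $|\tilde E'|\le C\ell$ and $|\tilde E''|\le C$. Here $C$ depends only on $C_0$.
\end{Lemma}

\begin{proof}
Take $K=[0,\ell]$. Put $f=E+\frac{23}2C_0x^2$, and let $\check f$ be the largest convex function below $f$. It equals $f$ at the ends of $K$. It is tangent to $f$ at the interior points of the contact set $\{\check f=f\}$, and it is affine on each complementary interval. Since $f''\le24C_0$, the derivative $\check f'$ is Lipschitz with constant $24C_0$. Moreover $\check f''=0$ off the contact set, and
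$$
\int_K\check f''\,dx=\check f'(\ell)-\check f'(0)\ge f'(\ell)-f'(0)\ge21C_0\ell .
$$
So the contact set has measure at least $\frac{21}{24}\ell=\frac78\ell$. Put $\tilde E=\check f-\frac{23}2C_0x^2$. Then $|\tilde E''|\le23C_0$. The other two bounds follow because $\tilde E=E$ at both ends of $K$.
\end{proof}

\subsection{Conjugation to the Schr\"odinger class}

The next lemma is due to Avila, Bochi and Damanik \cite{ABD}. We recall its proof, to make clear that no derivatives are lost for any real $r$.

\begin{Lemma}\label{proj}
Let $v\in C^r(\TT,\RR)$ with $v\not\equiv E$, and let $B_k\to S_{v,E}$ in $C^r$. Then there are $v_k\to v$ in $C^r$ such that $L_{v_k}(E)=L(B_k)$ for large $k$.
\end{Lemma}

\begin{proof}
Write $A=S_{v,E}$, and let $B$ be close to $A$. Choose a closed interval $K$ on which $v\ne E$, so short that $K-\alpha$, $K$ and $K+\alpha$ are disjoint. Choose open intervals $K_n\Subset\dots\Subset K_0\Subset K$ such that the sets $K_n-j\alpha$, $0\le j\le n$, cover $\TT$.

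Write $B=e^XA$. For a smooth cutoff $\rho$, put $Z(x+\alpha)=e^{\rho(x)X(x)}$. Then
$$
Z(x+\alpha)^{-1}B(x)Z(x)=e^{(1-\rho(x))X(x)}A(x)Z(x).
$$
This conjugation removes $X$ where $\rho=1$, and adds a new discrepancy only on $\operatorname{supp}\rho+\alpha$. Perform it successively for $m=n,\dots,1$, with $\rho=1$ on $K_m-m\alpha$ and $\rho$ supported in $K_{m-1}-m\alpha$. After step $m$, the cocycle differs from $A$ only on $\bigcup_{j<m}(K_{m-1}-j\alpha)$. So we may assume that $B=A$ outside $K_0$.

Let $S(t)=\left(\begin{smallmatrix}t&-1\\1&0\end{smallmatrix}\right)$. A matrix $M\in SL(2,\RR)$ with $M_{22}\ne0$ can be written uniquely as $S(t_3)S(t_2)S(t_1)$, with
$$
t_2=-M_{22},\qquad t_1=(1+M_{21})/t_2,\qquad t_3=(1-M_{12})/t_2 .
$$
Apply this to $M=A(x+\alpha)B(x)A(x-\alpha)$ for $x\in K$. Define $\tilde v$ by letting $E-\tilde v$ take the values $t_1,t_2,t_3$ at $x-\alpha,\ x,\ x+\alpha$, and put $\tilde v=v$ elsewhere. For $x\in K\setminus K_0$ these values are those of $E-v$, so $\tilde v\in C^r$. The cocycles $S_{\tilde v,E}$ and $B$ have the same product along each passage through $K-\alpha,\ K,\ K+\alpha$, and they agree at all other points. So they have the same exponent. All the operations used are continuous in $C^r$, and they give $\tilde v=v$ when $B=A$.
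\end{proof}

\end{document}
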